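\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\AGL}{\operatorname{AGL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
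\newcommand{\dT}{\breve T}
\newcommand{\pcom}{^{\wedge}_p}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\co}{\colon\thinspace}

\begin{document}

\title{The Steenrod problem of realizing normal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which finitely generated, evenly graded normal domains are cohomology rings of spaces, for coefficients in $\Z$, $\Z_p$ or $\F_p$. Over $\Z$ we prove that such a cohomology ring has to be a polynomial ring, so that it appears in the list of Andersen and Grodal. Over $\Z_p$ the rings which occur are the rings of invariants of the finite linear groups with the following property: every pointwise stabilizer in the associated torus either has order prime to $p$ or contains a standard copy of the affine group of $\F_p$. Over $\F_p$ they are the reductions of these rings. For odd $p$ this decides which modular rings of invariants, with their Steenrod operations, come from spaces. All the rings obtained are Cohen--Macaulay, and for $p\geq 5$ they include the invariants of groups of order divisible by $p$ which contain no reflections.
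\end{abstract}

\maketitle

\section{Introduction}

Steenrod's realization problem \cite{Ste61} asks for a description of the graded rings which are cohomology rings of spaces. For finitely generated polynomial rings it was solved by Andersen and Grodal \cite{AG08}. Here we solve it for finitely generated normal domains, i.e., domains which are integrally closed in their field of fractions. Over the integers the answer is that no singularities can occur.

\begin{thm}\label{mainZ}
Let $X$ be a space such that $H^*(X;\Z)$ is a finitely generated normal domain. Then $H^*(X;\Z)$ is a polynomial algebra over $\Z$. By \cite[Thm.~1.1]{AG08} it is therefore a tensor product of rings of the form $H^*(\C P^\infty;\Z)$, $H^*(B\SU(n);\Z)$ and $H^*(B\Sp(n);\Z)$.
\end{thm}

We deduce this from a solution at each prime, where many more rings occur. Before stating it we recall what was known.

Normal domains have been part of the subject since the work of Adams--Wilkerson \cite{AW80}. They showed that a finitely generated, evenly graded normal domain with an unstable action of the Steenrod algebra is, up to a purely inseparable extension, a ring of invariants $\F_p[V]^G$. This leaves the question of which rings of invariants come from spaces. If $p\nmid |G|$ they all do, by the construction of Clark--Ewing \cite{CE74}. If $p$ divides $|G|$ and the ring is polynomial, the question was settled by Dwyer--Miller--Wilkerson \cite{DMW92} and Notbohm \cite{Not99} for odd $p$, and by Andersen--Grodal \cite{AG08,AG09} for $p=2$. In that case the loop space has finite $\F_p$--cohomology, so the theory of $p$--compact groups \cite{DW94} applies. This tool is lost for other rings. Special classes have been studied, notably normal cyclic extensions of polynomial algebras by Hiller--Smith \cite{HS87}, but we know of no general result.

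To state our answer, let $L$ be a finitely generated free $\Z_p$--module and $W\leq\GL(L)$ a finite group. Write $\Z_p[L]$ for the symmetric algebra on the dual $L^*$, placed in degree $2$, and put $\dT=L\otimes\Z/p^\infty$. A \emph{parabolic} subgroup of $W$ is the pointwise stabilizer $W_A$ of a subset $A\subseteq\dT$. An \emph{affine} subgroup is a subgroup isomorphic to $\AGL_1(\F_p)=\F_p\rtimes\F_p^\times$ whose fixed subspace in $L\otimes\Q$ has codimension $p-1$. We call $W$ \emph{admissible} if
\begin{center}
\emph{every parabolic subgroup of order divisible by $p$ contains an affine subgroup.}
\end{center}

\begin{thm}\label{mainthm}
Let $\Lambda$ be $\Z_p$ or $\F_p$, and let $H$ be a finitely generated connected graded $\Lambda$--algebra, concentrated in even degrees, which is a normal domain. There is a space $Y$ with $H^*(Y;\Lambda)\cong H$ as graded $\Lambda$--algebras if and only if
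\[
H\cong\Lambda\otimes_{\Z_p}\Z_p[L]^W
\]
for some admissible group $W\leq\GL(L)$. Moreover, for every admissible $W$ this ring is a Cohen--Macaulay normal domain.
\end{thm}

The restriction to even degrees is automatic unless $\Lambda=\F_2$. Here are some examples. Groups of order prime to $p$ are admissible, and give the Clark--Ewing spaces. The admissible reflection groups are exactly the Weyl groups of the connected $p$--compact groups without torsion, and give the polynomial rings. For $p\leq3$ affine subgroups are generated by reflections, and these two sources account for everything.

\begin{cor}\label{small}
If $p\leq 3$, every ring realized in Theorem~\ref{mainthm} is the ring of invariants of a group of order prime to $p$ acting on a polynomial cohomology ring.
\end{cor}

For $p\geq5$ there are examples of a different kind, such as the permutation groups $\AGL_1(\F_p)$ on $\Z_p^{\,p}$ and $\PGL_2(\F_p)$ on $\Z_p^{\,p+1}$. They contain no reflections, and they are admissible because each subgroup of order $p$ has the same orbits as its normalizer, which is affine. We also obtain the answer to the question above about modular invariants.

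\begin{cor}\label{invariants}
Let $p$ be odd, $V$ a finite $\F_p$--vector space and $G\leq\GL(V)$. Then $\F_p[V]^G$, with $V^*$ in degree $2$, is isomorphic as an unstable algebra to the $\F_p$--cohomology of a space if and only if $(G,V)$ is isomorphic to $(W,L/p)$ for an admissible group $W\leq\GL(L)$.
\end{cor}

For instance, the invariants $\F_p[x_1,\dots,x_n]^{A_n}$ of the alternating group are realizable if and only if $n<p$. Indeed, for $n\geq p$ any lift of $A_n$ has $A_p$ as a parabolic subgroup, and $A_p$ does not contain $\AGL_1(\F_p)$.

\medskip
The proof is organized as follows. In Section~\ref{torus-section} we attach a maximal torus and a Weyl group $W$ to a space with normal cohomology, and compute the centralizers of its abelian subgroups. This follows the strategy of \cite{DMW92}, and uses results on mapping spaces in the spirit of Kuhn--Winstead \cite{KW96} and Dehon--Lannes \cite{DL99}. In Section~\ref{necessity-section} we prove that $W$ is admissible, by mapping an extraspecial group of order $p^3$ to the normalizer of the torus in two different ways. Section~\ref{group-section} describes the $p$--subgroups of an admissible group, without using the classification of finite simple groups. Section~\ref{existence-section} builds a space from this description, extending constructions of Aguad\'e \cite{Agu89} and Notbohm \cite{Not98} for particular reflection groups. When a Sylow $p$--subgroup of $W$ has order $p$, the local structure that we meet is familiar from the work of Oliver--Ruiz \cite{OR20} on fusion systems. Finally, in Section~\ref{Z-section}, we compare different primes to obtain Theorem~\ref{mainZ}.

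\medskip
\noindent{\em Notation and recollections:}
Cohomology has coefficients in $\F_p$ unless others are shown. We put $U=L\otimes\Q$, so that $\dT=U/L$, and $BT=K(L,2)\simeq(B\dT)\pcom$. We write $S=\Z_p[L]=H^*(BT;\Z_p)$. A homomorphism and the induced map of classifying spaces have the same name.

For an element or subgroup $Q$ of $W$, the \emph{support} $[Q]$ is the invariant complement of $U^Q$ in $U$, and $\overline Q$ is the pointwise stabilizer of $\dT^Q$. An element fixing the image in $\dT$ of a subspace of $U$ fixes that subspace. Hence $\overline Q$ and $Q$ have the same fixed subspace and support, and stabilizers of vectors are parabolic. Every parabolic subgroup is $W_A$ for a finite subgroup $A\leq\dT$. Two elements or subgroups are \emph{disjoint} if each fixes the support of the other pointwise; they then commute. A \emph{$p$--cycle} is an element $g$ of order $p$ with $\dim[g]=p-1$. Note that a finite $p$--subgroup of $\GL_{p-1}(\Q_p)$ has order at most $p$.

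We call a space \emph{even} if it has finitely many components, each simply connected and $\F_p$--complete, and its cohomology is a finitely generated algebra concentrated in even degrees. We use the following results, in which $V$ is an elementary abelian $p$--group.

\begin{enumerate}
\item[(R1)] Let $K$ be a finitely generated connected unstable algebra concentrated in even degrees. Each minimal prime of $K$ is the kernel of a finite map of unstable algebras $K\to\F_p[V]$. If $K$ is a domain, this embedding is unique up to $\GL(V)$ \cite{AW80,Rec84}. The integral closure of $K$ is then $D^G$, for a group $G\leq\GL(V)$ and a $G$--invariant subalgebra $D=\F_p[t_1^{q_1},\dots,t_n^{q_n}]$, where the $t_i$ are a basis of $V^*$ and the $q_i$ are powers of $p$ \cite{Wil02,Neu06}.

\item[(R2)] If $Y$ is $\F_p$--complete with cohomology of finite type, then $[BV,Y]$ is the set of maps of unstable algebras $H^*(Y)\to H^*(BV)$. Lannes' functor $T_V$ is exact. If $Y$ is even, then $\Map(BV,Y)$ is even, with cohomology $T_VH^*(Y)$. See \cite[\S\S2--3]{Lan92}, and \cite{DW98} for finite generation.

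\item[(R3)] An even space with polynomial cohomology is the classifying space of a connected $p$--compact group \cite[Prop.~2.2]{AG08}. Its maximal tori are conjugate \cite{DW94}, and its $\Z_p$--cohomology restricts isomorphically to the invariants of its Weyl group \cite[Thm.~12.1]{AGMV08}.
\end{enumerate}

\section{From spaces to rings of invariants}\label{torus-section}

A \emph{realization} of $W\leq\GL(L)$ is a connected even space $X$ together with a map $\nu\co BT\to X$, such that $\nu w\simeq\nu$ for all $w\in W$ and $\nu^*$ maps $H^*(X;\Z_p)$ isomorphically onto $S^W$. The purpose of this section is to prove the following two statements.

\begin{prop}\label{weyl}
Let $Y$ be a space such that $H^*(Y)$ is finitely generated and concentrated in even degrees. If $H^*(Y;\Z_p)$ or $H^*(Y)$ is a normal domain, then $Y\pcom$ is a realization of some finite group $W\leq\GL(L)$.
\end{prop}

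\begin{prop}\label{cent}
Let $X$ be a realization of $W$ and $A$ a finite abelian $p$--group. Then $a\mapsto\nu a$ induces a bijection $\Hom(A,\dT)/W\to[BA,X]$. For each $a$ the map
\[
\nu_a\co BT\simeq\Map(BA,BT)_a\to\Map(BA,X)_{\nu a}
\]
makes its target a realization of $W_{a(A)}$.
\end{prop}

Both rest on the next lemma, versions of which are in \cite{KW96,DL99}.

\begin{lemma}\label{even}
Let $Y$ be an even space and $A$ a finite abelian $p$--group.
\begin{enumerate}
\item $\Map(BA,Y)$ is even.
\item If a map $Y'\to Y$ of even spaces is injective on cohomology, then so is $\Map(BA,Y')\to\Map(BA,Y)$.
\item Every map $B(A\times\Z/p^k)\to Y$ extends over $B(A\times\Z/p^{k+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the exponential law it is enough to treat the spaces $Y_k=\Map(B\Z/p^k,Y)$, which we do by induction on $k$. Suppose that $Y_k$ is even. The circle $\mathbb T=S^1/(\Z/p^k)$ acts on $B\Z/p^k=ES^1/(\Z/p^k)$, hence on $Y_k$, and $Y_{k+1}\simeq Y_k^{h\Z/p}$ for the inclusion $\iota\co\Z/p\to\mathbb T$. Let $Z$ be the $\F_p$--completion of $(Y_k)_{h\mathbb T}$. The Serre spectral sequence collapses, so $Z$ is even, and $H^*(Z)$ is free over $H^*(B\mathbb T)=\F_p[u]$ with quotient $H^*(Y_k)$. Let $M$ be the union of the components of $\Map(B\Z/p,Z)$ which lie over $\iota$. It is even by (R2), and there is a fibration
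\[
Y_{k+1}\to M\to\Map(B\Z/p,B\mathbb T\pcom)_\iota\simeq B\mathbb T\pcom .
\]
The group $B\Z/p$ acts on $M$ by translation in the source. Since $H^*(M)$ is even, the coaction lands in $\F_p[u]\otimes H^*(M)$, and it takes $u$ to $u\otimes1+1\otimes u$. So $H^*(M)$ is a Hopf module over $\F_p[u]$, and is therefore free on its primitive elements. By the Eilenberg--Moore spectral sequence $H^*(Y_{k+1})\cong H^*(M)/u$, which is naturally isomorphic to the space of primitives. As $u$ is non-zero on each component of $M$, these components map onto $\pi_2(B\mathbb T\pcom)$, so the components of $Y_{k+1}$ are simply connected. This proves (1).

Injectivity on cohomology passes from $Y_k$ to $Z$ by the collapse of the spectral sequence, from $Z$ to $M$ by exactness of $T_{\Z/p}$, and then to the primitives. This proves (2). Finally, $u$ is not nilpotent on any component of $Z$. By (R1) and (R2) each component thus receives a map from $B\Z/p$ lying over $\iota$. So each component of $Y_k$ has a homotopy fixed point, which is (3).
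\end{proof}

\begin{proof}[Proof of Proposition~\ref{weyl}]
The space $X=Y\pcom$ is even, and $H=H^*(X;\Z_p)$ is finitely generated and torsion free, with $H/p=H^*(X)$. Let $n$ be the Krull dimension of $H/p$. Take $L$ of rank $n$ and let $V\leq\dT$ be the kernel of multiplication by $p$, so that $S/p=\F_p[V]$. By (R1) and (R2) there is a map $BV\to X$ making $S/p$ finite over $H/p$. By Lemma~\ref{even}(3) it extends step by step over $B\dT$, and so gives a map $\nu\co BT\to X$. Then $S$ is finite over $H$, and both have dimension $n+1$.

If $H/p$ is a domain, then $H/p\to S/p$ is injective for dimension reasons, and hence so is $H\to S$. If $H$ is a normal domain, then $H\to S$ is injective for dimension reasons, and $H\cap pS=pH$ by normality. In both cases we have inclusions $H\subseteq S$ and $H/p\subseteq S/p$. They have the same degree $d$, as one sees from the Poincar\'e series. Let $W$ be the group of all $w\in\GL(L)$ with $\nu w\simeq\nu$. It fixes $H$ and is therefore finite. It suffices to prove that $|W|\geq d$. For then $H\subseteq S^W$ and $H/p\subseteq S^W/p$ are finite and birational, one of them is an equality by normality, and hence both are.

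Write the integral closure of $H/p$ as $D^G$, as in (R1), so that $d=|G|\,[S/p:D]$. Let $C$ be the component of $\nu|_{BV}$ in $\Map(BV,X)$, and let $\tilde\nu\co BT\to C$ be adjoint to $(v,\tau)\mapsto\nu(v+\tau)$. We have $T_VD=\prod_{\End(V)}D$, and the endomorphisms of $V$ which fix $H/p$ are the elements of $G$. Exactness of $T_V$ thus shows that $\tilde\nu$ induces an inclusion
\[
H^*(C)\subseteq\Bigl(\prod\nolimits_GD\Bigr)^G\cong D\subseteq S/p .
\]
Since $BV$ acts on $C$, compatibly with $\tilde\nu$, the subalgebra $H^*(C)$ is a subcomodule of the cocommutative Hopf algebra $S/p$. It is therefore a Hopf subalgebra, and is polynomial by Borel's structure theorem. By (R3), $C$ is the classifying space of a connected $p$--compact group of rank $n$, and $\tilde\nu$ is a maximal torus, as $S/p$ is finite over $H^*(C)$. Its Weyl group $W_C$ has order $[S/p:H^*(C)]\geq[S/p:D]$.

By (R2), precomposition with $\gamma\in G$ is a self-equivalence $\theta_\gamma$ of $C$. Since maximal tori are conjugate, there are $|W_C|$ elements $w\in\GL(L)$ with $\theta_\gamma\tilde\nu\simeq\tilde\nu w$. Evaluation at the base point of $BV$ shows that they lie in $W$. For such a $w$, the maps $\nu(\gamma v+v')$ and $\nu(v+wv')$ on $BV\times BV$ are homotopic. Setting $v'=-\gamma v$, we find that $\nu\circ(1-w\gamma)$ is null on $BV$. Since $S/p$ is finite over $H/p$, this forces $w|_V=\gamma^{-1}$. So different $\gamma$ give different $w$, and $|W|\geq|G||W_C|\geq d$.
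\end{proof}

\begin{proof}[Proof of Proposition~\ref{cent}]
By induction on the number of cyclic factors we may assume that $A$ is cyclic. Fix a generator, and write $t\in\dT$ for its image under $a$. As $S^W$ is a pure submodule of $S$, the map $\nu$ is injective on cohomology. By Lemma~\ref{even}(2) so is $\coprod_a\nu_a$. In particular every map $BA\to X$ is homotopic to some $\nu a$.

Write $K(-)$ for $K^0(-;\Z_p)$. For $\chi\in L^*$ let $e^\chi\in K(BT)$ be the $p$--adic line bundle with Chern class $\chi$, and let $\gen{\chi,-}\co\dT\to\mu_{p^\infty}$ be the corresponding character. The Atiyah--Hirzebruch spectral sequences of $X$ and $BT$ collapse, and $H^*(X;\Z_p)=S^W$, so $K(X)\to K(BT)^W$ is an isomorphism. Hence $f_\chi=\sum_{w\in W}e^{\chi w}$ lies in $K(X)$. Its image in $K(BA)=R(A)\otimes\Z_p$ has character value $\sum_w\gen{\chi,wt}$ at the generator. By linear independence of the characters of $L^*$, these values determine the orbit $Wt$. This proves the first assertion.

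Let $C=\Map(BA,X)_{\nu a}$. The maps $\nu_{wa}$, $w\in W$, are jointly injective on $H^*(C)$, and $\nu_{wa}w\simeq\nu_a$. So $\nu_a$ alone is injective on $H^*(C)$, and is $W_t$--invariant up to homotopy. Thus $H^*(C;\Z_p)$ is a pure submodule of $S^{W_t}$, and it suffices to show that the two agree after tensoring with $F=\Q_p(\mu_{|A|})$. Pull $f_\chi$ back to $K(BA\times C)=R(A)\otimes K(C)$, evaluate at the generator of $A$, and take the component of degree $2j$ of the Chern character. This shows that
\[
\sum_{w\in W}\gen{\chi,wt}\,(\chi w)^j\in H^{2j}(C;\Z_p)\otimes F .
\]
The coefficients depend only on the class $\chi_0$ of $\chi$ modulo $|A|$, and the $j$th powers of the elements of such a class span $S^{2j}\otimes F$. So $\sum_w\gen{\chi_0,wt}\,s\circ w$ lies in $H^*(C;\Z_p)\otimes F$ for all $s\in S$. Multiplying by $\gen{\chi_0,t}^{-1}$ and averaging over $\chi_0$ gives $\sum_{w\in W_t}s\circ w$. These elements span $S^{W_t}\otimes F$.
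\end{proof}

\section{From realizations to admissible groups}\label{necessity-section}

We now establish the restriction which a realization imposes on $W$.

\begin{prop}\label{necessity}
If $W\leq\GL(L)$ has a realization, then $W$ is admissible.
\end{prop}

We need three lemmas. In the first two, $X$ is a realization of $W$.

\begin{lemma}\label{normalizer}
There is an extension $1\to\dT\to N\to W\to1$, inducing the given action on $\dT$, and a map $\mu\co BN\to X$ extending $\nu$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{cent} to the kernels of $p^k$ on $\dT$, whose stabilizers are trivial for large $k$, and take the homotopy limit. This shows that $\Map(BT,BT)_1\to\Map(BT,X)_\nu$ is an equivalence. An endomorphism $w$ of $L$ with $\nu w\simeq\nu$ fixes $S^W$, and so lies in $W$. Hence, once $\nu$ is made a fibration, the monoid of self-maps of $BT$ over $X$ has contractible components, and its group of components is $W$. The Borel construction of its action on $BT$ maps to $X$. It has homotopy groups $W$ and $L$, and its $k$--invariant in $H^3(W;L)\cong H^2(W;\dT)$ defines $N$.
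\end{proof}

\begin{lemma}\label{lifting}
Let $\Gamma$ be a finite $p$--group with an abelian subgroup $A$ of index $p$, and let $f\co B\Gamma\to X$ be a map with $f|_{BA}\simeq\nu\varphi$, where $\varphi\co A\to\dT$. If $W_{\varphi(A)}$ has order prime to $p$, then $\varphi$ extends to a homomorphism $\rho\co\Gamma\to N$ with $\mu\rho\simeq f$.
\end{lemma}

\begin{proof}
The group $\pi=\Gamma/A$ acts on $BA=E\Gamma/A$, and $\Map(B\Gamma,-)\simeq\Map(BA,-)^{h\pi}$. The component $C=\Map(BA,X)_{\nu\varphi}$ is $\pi$--invariant, and $f$ is a section $s$ of $C_{h\pi}\to B\pi$. By Proposition~\ref{cent} the component $C'=\Map(BA,BN)_\varphi\simeq BC_N(\varphi(A))$ is also $\pi$--invariant. The map $C'\to C$ is an $\F_p$--equivalence, since both spaces have $\Z_p$--cohomology $S^{W_{\varphi(A)}}$. Now $C'_{h\pi}=BG$, where $G$ contains $\dT$ as a normal subgroup of finite index. Let $G_p$ be the preimage of a Sylow $p$--subgroup of $G/\dT$. Then $BG_p\to C_{h\pi}$ is injective on cohomology.

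The space $C_{h\pi}$ is $\F_p$--complete \cite[II.5.1]{BK72}. By (R2), using exactness of $T_\pi$ in degree $0$, the map $s$ lifts up to homotopy to $(BG_p)\pcom$. It lifts further to $BG_p$, since the fiber of $BG_p\to(BG_p)\pcom$ is $K(U,1)$. By homotopy lifting we obtain a section of $C'_{h\pi}\to B\pi$ whose image is vertically homotopic to $s$. This section is a map $B\Gamma\to BN$ lifting $f$, whose restriction to $BA$ lies in $C'$. It is induced by a homomorphism, which after conjugation extends $\varphi$.
\end{proof}

\begin{lemma}\label{pgroup}
For any finite $W\leq\GL(L)$ and any $p$--subgroup $Q\leq W$, the centralizer of $Q$ in $\overline Q$ is a $p$--group.
\end{lemma}

\begin{proof}
Let $c$ be an element of order prime to $p$ in this centralizer. Then $\dT=\dT^c\oplus(c-1)\dT$ as a $Q$--module. As $\dT^Q\subseteq\dT^c$, the $p$--group $Q$ has no non-zero fixed point on the second summand. So this summand is zero, and $c=1$.
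\end{proof}

\begin{proof}[Proof of Proposition~\ref{necessity}]
Parabolic subgroups of $W$ have realizations by Proposition~\ref{cent}. We may therefore assume that $p$ divides $|W|$ but not the order of any proper parabolic subgroup, and we have to find an affine subgroup of $W$. Put $Z=\dT^W$. Every non-trivial $p$--element $g\in W$ has $\overline g=W$, hence $\dT^g=Z$ and $[g]=[W]$. So $p$--subgroups act freely on $[W]\setminus0$, and $W$ has no subgroup $(\Z/p)^2$. Moreover $(g-1)\dT$ is the image $\dT_1$ of $[W]$ in $\dT$. It follows that
\begin{equation}\label{conj}
\text{if $x\in N$ maps to a non-trivial $p$--element of $W$, then all of $\dT_1x$ is conjugate to $x$.}
\end{equation}
For a $p$--element $\gamma\in N$, Proposition~\ref{cent} gives $\mu|_{B\gen\gamma}\simeq\nu a$, and we put $\kappa(\gamma)=Wa(\gamma)\in\dT/W$. This is a class function, with $\kappa(\tau)=W\tau$ for $\tau\in\dT$.

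Choose $g\in W$ of order $p$ and a lift $x\in N$. Write $\dim[g]=k(p-1)$. Since $L\cap[g]$ is free of rank $k$ over $\Z_p[\zeta_p]$, we have $\dT_1^g\cong(\Z/p)^k$. Let $Z_0\leq Z$ be a finite subgroup containing $x^p$ and $\dT_1^g$. On the abelian group $\gen{x,Z_0}$ we have $\mu\simeq\nu\varphi$ for some $\varphi$. The restriction of $\varphi$ to $Z_0$ is $W$--conjugate to the inclusion, and so is the inclusion. Put $t=\varphi(x)$. For $c\in\dT_1^g$, \eqref{conj} gives
\[
W(t+c)=\kappa(cx)=\kappa(x)=Wt .
\]
Hence $t\notin Z$, and $W_t$ has order prime to $p$. Furthermore $w\mapsto wt-t$ is a homomorphism from
\[
W'=\{w\in W\mid wt-t\in\dT_1^g\}
\]
onto $\dT_1^g$, with kernel $W_t$. So $W'$ contains $(\Z/p)^k$, and $k=1$. Thus $g$ is a $p$--cycle, and $\gen g$ is a Sylow subgroup of $W$. For $p=2$ we are done, so let $p$ be odd.

Replacing $\varphi$ by a $W$--conjugate we may assume that $g\in W'$. Then $c=(g-1)t$ generates $\dT_1^g$. Choose $y\in\dT_1$ with $(g-1)y=c$. We have $py=0$, because $(\zeta_p-1)^2$ divides $p$. Also $z=y-t$ lies in $Z$. Enlarging $Z_0$ and replacing $x$ by $zx$, we may assume that $t=y$; this does not change $W'$. Then $\varphi(x^p)=0$, so $x^p=1$. Hence $\Gamma=\gen{x,y}$ is extraspecial of order $p^3$, with center $\gen c$.

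Apply Lemma~\ref{lifting} to $\mu|_{B\Gamma}$ and $A=\gen{x,c}$. We obtain $\rho\co\Gamma\to N$ with $\rho(x)=y$, $\rho(c)=c$ and $\kappa\rho=\kappa$. The element $\rho(y)$ does not commute with $\rho(x)\in\dT$, so its image in $W$ has order $p$. For $i\in\F_p^\times$, two applications of \eqref{conj} now give
\[
\kappa(y^i)=\kappa\bigl(\rho(y)^i\bigr)=\kappa\bigl(\rho(y)^iy\bigr)=\kappa\bigl(\rho(y^ix)\bigr)=\kappa(y^ix)=\kappa(x)=Wy .
\]
In additive notation, there is $w\in W$ with $wy=iy$. This element normalizes $W'$. By the Frattini argument we can multiply it by an element of $W'$ so that $wgw^{-1}=g^b$ for some $b$, and still $wy\equiv iy$ modulo $\gen c$. Then $c=wc=(g^b-1)wy=bic$, so $b=i^{-1}$. Thus $N_W(\gen g)$ maps onto $\Aut(\gen g)$. The kernel is $\gen g$ by Lemma~\ref{pgroup}, and so $N_W(\gen g)$ is an affine subgroup.
\end{proof}

\section{The $p$--subgroups of admissible groups}\label{group-section}

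Throughout this section $W\leq\GL(L)$ is admissible. Its parabolic subgroups are then admissible too. We begin with the facts needed for Theorem~\ref{mainZ}, and then prove the finer Proposition~\ref{standard}, on which the construction of spaces depends.

\begin{prop}\label{cycles}
\begin{enumerate}
\item For each $p$--cycle $g\in W$, the normalizer $F_g$ of $\gen g$ in $\overline g$ is an affine subgroup.
\item The subgroup generated by the $p$--cycles has index prime to $p$ in $W$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{disjoint}
For odd $p$, two $p$--cycles in a finite $p$--group $P\leq\GL(U)$ are disjoint or generate the same subgroup.
\end{lemma}

\begin{proof}
Decompose $U$ into irreducible $\Q_p[P]$--modules. A $p$--cycle acts non-trivially on just one summand, so we may assume that $U$ is irreducible. A central element of order $p$ then makes $U$ a vector space over $\Q_p(\zeta_p)$, on which the $p$--cycles are reflections. Over the algebraic closure of this field $P$ is monomial. A monomial reflection of odd order is diagonal, with one entry different from $1$, and the lemma follows.
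\end{proof}

\begin{proof}[Proof of Proposition~\ref{cycles}]
(1) The group $\overline g$ acts faithfully on $[g]$, so it has $\gen g$ as a Sylow subgroup. By admissibility and Sylow's theorem $F_g$ contains an affine subgroup. By Lemma~\ref{pgroup} it has order at most $p(p-1)$.

(2) We use induction on $|W|$. Let $W_0$ be the subgroup in question, $P\neq1$ a Sylow $p$--subgroup, and $D$ the subgroup generated by the $p$--cycles in $P$. By admissibility $D\neq1$. It is a product of pairwise disjoint groups $D_i$, permuted by $P$, each of which is a maximal finite $p$--subgroup of $\GL([D_i])$. For odd $p$ this follows from Lemma~\ref{disjoint}. For $p=2$ take the irreducible factors of the reflection group $D$. By the list of $\Q_2$--reflection groups \cite{CE74} they have type $A_1$ or $B_2$, and a finite $2$--subgroup of $\GL_2(\Q_2)$ has order at most $8$.

Let $y\in P$, and let $l$ be the length of its orbit through $D_1$. Then $y^l$ acts on $[D_1]$ as some $d\in D_1$, and $(yd^{-1})^l$ acts trivially on $[D_1]$. Summing over an orbit, we find a non-zero vector of $[D]$ fixed by $yd^{-1}$. The stabilizer of this vector is a proper parabolic subgroup. By induction its $p$--elements lie in $W_0$. Hence $yd^{-1}\in W_0$ and $y\in W_0$.
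\end{proof}

\emph{For the rest of this section we assume that $p\geq5$.}

\begin{lemma}\label{decomp}
Every $e\in W$ of order $p$ is in a unique way a product of pairwise disjoint $p$--cycles of $W$, called the cycles of $e$. They lie in $\overline e$. A $p$--cycle of $W$ which commutes with $e$ is a power of one of them, or is disjoint from all of them.
\end{lemma}

\begin{proof}
Choose a $p$--cycle $g$ in a Sylow subgroup of $\overline e$ containing $e$. If $e$ did not normalize $\gen g$, then by Lemma~\ref{disjoint} it would have a non-zero fixed vector in $\bigoplus_ie^i[g]\subseteq[e]$, which is impossible. So $e$ centralizes $g$, and we may assume that it acts on $[g]$ as $g$ does. Then $eg^{-1}\in\overline e$ is disjoint from $g$ and has smaller support than $e$. By induction $e=g_1\cdots g_k$, with disjoint $p$--cycles $g_i\in\overline e$.

The factors of any two such decompositions within $\overline e$ lie in a common $p$--group, by Lemma~\ref{pgroup}. A $p$--cycle with support in $[e]$ cannot be disjoint from all $g_i$, so by Lemma~\ref{disjoint} the two decompositions agree. It follows that a $p$--cycle $h\in W$ commuting with $e$ permutes the $g_i$, and so generates a $p$--group together with them. Lemma~\ref{disjoint} now gives the last assertion, which in turn gives uniqueness in $W$.
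\end{proof}

The next lemma produces reflections as soon as $p$--cycles are permuted.

\begin{lemma}\label{symmetric}
Let $g\in W$ be a $p$--cycle and $e\in W$ an element of order $p$ such that the conjugates $g_i=e^ige^{-i}$, $i\in\F_p$, are pairwise disjoint. Then all $g_i$ lie in a reflection subgroup of $W$ of type $A_{p^2-1}$.
\end{lemma}

\begin{proof}
The element $f=\prod_ig_i$ commutes with $e$, so it permutes the cycles of $e$. A cycle of $e$ is not a power of any $g_i$, as it commutes with $e$. If it commutes with $f$, it is therefore disjoint from all $g_i$ by Lemma~\ref{decomp}. Removing such cycles from $e$, we may assume that $f$ permutes the cycles of $e$ freely, with $m$ orbits, say.

Put $E=\gen{e,f}\cong(\Z/p)^2$. The $E$--module $[f]$ is induced from the $\gen f$--module $[g_0]$. Over $\overline\Q_p$ it is thus the sum of the characters which are non-trivial on $f$, each taken once. In the same way $[e]$ contains each character which is non-trivial on $e$ exactly $m$ times. Hence $m=1$, the roles of $e$ and $f$ are symmetric, and $[E]$ contains each non-trivial character of $E$ once.

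We claim that $E$ is its own centralizer in $\overline E$. This centralizer is a $p$--group by Lemma~\ref{pgroup}. An element $c$ of it permutes the $g_i$ as a power of $e$ does. After multiplying by an element of $E$, we may thus assume that $c$ centralizes each $g_i$ and acts trivially on $[g_0]$, and hence on $[f]$. Its support then lies in $[E]\cap U^f$, a subspace of $[e]$ of dimension $p-1$. If $c\neq1$, it is a $p$--cycle, and by Lemma~\ref{decomp} a power of a cycle of $e$. But no cycle of $e$ commutes with $f$. This proves the claim.

Let $N$ be the normalizer of $E$ in $\overline E$, so that $N/E\leq\GL(E)$. The group $M=\prod_iF_{g_i}\leq\overline f$ is normalized by $E$, and $M\cap E=\gen f$. The element $\prod_ig_i^i$ of $M$ centralizes $f$ and conjugates $e$ to $fe$. The elements $\prod_ie^ise^{-i}$, $s\in F_g$, centralize $e$ and conjugate $f$ to all its non-trivial powers. So the image of $M\cap N$ in $\GL(E)$ is the group of all automorphisms which preserve $\gen f$ and are trivial on $E/\gen f$. This group is isomorphic to $\AGL_1(\F_p)$. Together with its counterpart for $e$ it generates $\GL(E)$, so $N/E=\GL(E)$. The extension splits, because $-1$ is central in $\GL(E)$. Write $N=E\rtimes G$, and let $G_f\leq G$ correspond to the image of $M\cap N$. The subgroup $M\cap N$ is normal of index $p$ in $EG_f$, and $G_f$ is generated by elements of order prime to $p$. Hence $G_f\leq M$.

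Now $G$ permutes the non-trivial characters of $E$ transitively, and $G_f$ is the stabilizer of a character with kernel $\gen f$. It acts trivially on the corresponding eigenline, since $M$ fixes $U^f$. So $G$ fixes a non-zero vector of $[E]\otimes\overline\Q_p$, and hence a non-zero vector $v\in[E]$. As $[E]$ is an irreducible $N$--module of dimension $p^2-1$, the map $\Q_p[E]\to[E]$, $a\mapsto av$, is onto, and its kernel consists of the constants. Thus $\Omega=Ev$ has $p^2$ elements, and $N$ acts on it as $\AGL_2(\F_p)$. The symmetric group of $\Omega$ acts on $U=[E]\oplus U^E$ as a reflection group of type $A_{p^2-1}$.

The group $G_f$ permutes the characters in $[f]$ simply transitively, so $[f]^{G_f}$ is a line. As $G_f\leq M$ preserves each $[g_i]$, this line lies in one of them, say $[g_0]$. Then $v\in[g_0]\oplus U^f$. Consequently $g_0$ acts as $f$ on the points $f^av$, and fixes the remaining points of $\Omega$. So $\gen{N,g_0}$ is a primitive permutation group on $\Omega$ which contains a cycle of length $p\leq|\Omega|-3$. By Jordan's theorem it contains the alternating group. As $\AGL_2(\F_p)$ contains odd permutations, it is the full symmetric group.
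\end{proof}

Let $R$ be the subgroup of $W$ generated by all reflections. It is a product of pairwise disjoint irreducible reflection groups. Call a factor \emph{large} if its rank is at least $p^2-1$. By \cite{CE74} a large factor $R_i$ is either a monomial group $G(m,r,n)$ on $\Q_p^n$ with $1<m\mid p-1$, or $\fS_n$ on the sum zero hyperplane of $\Q_p^n$, in which case we put $m=1$. In these coordinates a linear isomorphism carrying one large factor onto another is a scalar multiple of an element of $G(m,1,n)$; see \cite[Prop.~3.13]{BMM99}. In particular, a finite $p$--group normalizing $R_i$ acts on $[R_i]$ as a subgroup of $R_i$. A $p$--cycle normalizes each $R_i$ for dimension reasons. It therefore lies in one large factor or is disjoint from all of them.

We define two kinds of subgroups $\Delta\leq W$, called \emph{blocks}, each with an action on a set $\Omega_\Delta$.
\begin{itemize}
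\item In a large factor, choose a set $\Omega_\Delta$ of coordinates whose size is a positive multiple of $p$, and an $m$th root of unity $\xi_j$ for each $j\in\Omega_\Delta$. The group which permutes the vectors $\xi_je_j$ arbitrarily, and fixes the other basis vectors, is a \emph{symmetric block}.
\item If $g$ is a $p$--cycle which lies in no large factor, then $F_g$ is an \emph{affine block}. Here $\Omega_\Delta$ is the set of the $p$ complements to $\gen g$ in $F_g$.
\end{itemize}
A \emph{standard} subgroup is a product, possibly empty, of pairwise disjoint blocks. Conjugation by $W$ preserves these notions. If $\Sigma\leq\Sigma'$ are standard, then each block of $\Sigma$ lies in a unique block of $\Sigma'$, which is of the same kind. This is seen by considering the reflections in a symmetric block and the $p$--cycles in an affine one.

\begin{prop}\label{standard}
Every $p$--subgroup $Q\leq W$ is contained in a smallest standard subgroup.
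\end{prop}

\begin{proof}
Let $P\geq Q$ be a Sylow $p$--subgroup. By a \emph{piece} we mean either a group $P\cap R_i$, with associated space $[R_i]$, or a group $\gen g$, with associated space $[g]$, where $g\in P$ is a $p$--cycle lying in no large factor. The pieces are pairwise disjoint and are permuted by $P$. Each acts on its space in the same way as its normalizer in $P$ does, since $P\cap R_i$ is a Sylow subgroup of the subnormal subgroup $R_i$. Each piece contains a $p$--cycle, and each $p$--cycle of $P$ lies in a piece.

We claim that $P$ is the product $P_1$ of the pieces. If not, take $y\in P\setminus P_1$ with $y^p\in P_1$. As in the proof of Proposition~\ref{cycles}, we can multiply $y$ by an element of $P_1$ so that $y^l$ acts trivially on the spaces of each orbit of pieces, where $l\in\{1,p\}$ is the length of the orbit. Then $y^p=1$. If $y$ moved a piece, Lemma~\ref{symmetric} would put $p$--cycles from different pieces into one large factor, which is impossible. So $y$ acts trivially on all the spaces, and centralizes every $p$--cycle of $P$. By Lemma~\ref{decomp} the $p$--cycles of $P$ and the cycles of $y$ generate an abelian $p$--group. No $p$--subgroup contains more $p$--cycles than $P$, so the cycles of $y$ lie in $P$. Then $y\in P_1$, a contradiction.

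Thus each $q\in Q$ is uniquely a product of elements $q_i\in R_i$ and an element $q'$ disjoint from all large factors, and the cycles of $q'$ lie in $P$. By Lemma~\ref{decomp}, a standard subgroup contains $Q$ if and only if it contains $F_g$ for each cycle $g$ of each $q'$, and contains the projections $Q_i\leq R_i$ of $Q$. As $p\nmid m$, an element of $Q_i$ which preserves a coordinate line fixes it pointwise. The non-trivial $Q_i$--orbits of basis vectors therefore define disjoint symmetric blocks, whose product is the smallest standard subgroup containing $Q_i$. The product of all these blocks and the groups $F_g$ is the required subgroup.
\end{proof}

It remains to describe how a standard subgroup acts on the lattice. For a block $\Delta$ let $L_\Delta\subseteq\Z_p^{\Omega_\Delta}$ consist of the vectors with coordinate sum zero. Let $L_\Delta^\sharp\subseteq L_\Delta\otimes\Q$ consist of the vectors whose coordinates are all congruent modulo $\Z_p$. Then $L_\Delta^\sharp/L_\Delta\cong\Z_p/|\Omega_\Delta|$, with trivial action.

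\begin{lemma}\label{lattice}
For each block $\Delta$ there is an equivariant identification $[\Delta]=L_\Delta\otimes\Q$, unique up to $\Z_p^\times$, under which $L\cap[\Delta]=L_\Delta$. The projection $U\to[\Delta]$ then maps $L$ into $L_\Delta^\sharp$. For a standard subgroup $\Sigma=\prod\Delta$ we have $L\cap[\Sigma]=\bigoplus L_\Delta$.
\end{lemma}

\begin{proof}
Uniqueness follows from absolute irreducibility. Let $\Delta=F_g$. Then $[\Delta]\cong L_\Delta\otimes\Q$, the only faithful representation of dimension $p-1$. This is a line over $\Q_p(\zeta_p)$, so $L\cap[\Delta]=(g-1)^iL_\Delta$ for some $i\in\Z$. The group $\Delta$ acts on $(g-1)^{i-1}L_\Delta/(g-1)^iL_\Delta$ by the $i$th power of its character on $\gen g$. This quotient lies in $\dT^g$, which $\Delta$ fixes. So $p-1$ divides $i$, and after rescaling by a power of $p$ we have $i=0$. As $(g-1)L\subseteq L_\Delta$, the projection of $L$ lies in $(g-1)^{-1}L_\Delta=L_\Delta^\sharp$.

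For a symmetric block, scale the identification so that the roots $e_j-e_k\in L_\Delta$ are primitive in $L$. Applying $1-s$ for the reflections $s\in\Delta$ shows that $L$ projects into $L_\Delta^\sharp$. The same argument applies to the symmetric group on any $p+1$ vectors $\xi_je_j$ with distinct indices in a large factor, and there the two lattices coincide. Hence $L\cap[g]$ is spanned by primitive roots, for every $p$--cycle $g\in\Delta$. So for blocks of either kind, $L\cap[g]\subseteq L_\Delta$ for all $p$--cycles $g\in\Delta$.

It remains to show that an element $l\in L\cap[\Sigma]$ with $pl\in\bigoplus L_\Delta$ lies in $\bigoplus L_\Delta$. The coordinates of its component in $[\Delta]$ lie in a single coset of $\Z_p$ in $p^{-1}\Z_p$. Partition each $\Omega_\Delta$ into sets of size $p$. The coordinate sum over each of these sets lies in $\Z_p$, and after subtracting an element of $\bigoplus L_\Delta$ all these sums are zero. Then $l=(e-1)u$ for some $u\in U$, where $e=\prod g_j$ is a product of $p$--cycles of $\Sigma$, one for each set. The class of $u$ lies in $\dT^e$, so by Lemma~\ref{decomp} it is fixed by each $g_j$. Therefore $l=\sum(g_j-1)u$ lies in $\sum(L\cap[g_j])\subseteq\bigoplus L_\Delta$.
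\end{proof}

\section{From admissible groups to spaces}\label{existence-section}

This section contains the converse to Proposition~\ref{necessity}.

\begin{prop}\label{existence}
Every admissible group $W\leq\GL(L)$ has a realization. The ring $S^W$ is Cohen--Macaulay, and $S^W/p$ is normal. For odd $p$ we have $S^W/p=(S/p)^W$.
\end{prop}

For odd $p$, a finite subgroup $W\leq\GL(L)$ acts faithfully on $L/p$, so $(S/p)^W$ is the integral closure of $S^W/p$. In that case normality of $S^W/p$, the equality $S^W/p=(S/p)^W$, and the vanishing of $H^1(W;S)$ are all equivalent. We first treat the cases covered by $p$--compact groups.

\begin{lemma}\label{reflection}
Let $W$ be admissible, and let $R$ be the subgroup generated by its reflections. Assume that $p\leq3$ or that $W=R$. Then $[W:R]$ is prime to $p$, the ring $S^R$ is a polynomial cohomology ring, and Proposition~\ref{existence} holds for $W$.
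\end{lemma}

\begin{proof}
Make $(R,L)$ into a $\Z_p$--root datum $\mathbf D$ by letting the coroot of each reflection $s$ generate $L\cap[s]$. By \cite[Thm.~1.2]{AG09} there is a connected $p$--compact group $X$ with root datum $\mathbf D$, and $\Out(BX)\cong\Out(\mathbf D)$. Let $A\leq\dT$ be finite, and let $R'$ be generated by the reflections in $W_A$. Since the coroots are primitive, the group of components of the centralizer of $A$ in $X$ is $R_A/R'$, and this is a $p$--group \cite[Thm.~7.6]{DW95}, \cite[Prop.~8.4(3)]{AG09}.

For each $p$--cycle $g\in W_A$ the group $F_g\leq W_A$ lies in $R'$. If $p\leq3$, this is because $F_g$ is a reflection group. If $p\geq5$ and $W=R$, it is because $F_g$ is generated by elements of order prime to $p$. By Proposition~\ref{cycles}, $[W_A:R']$ is prime to $p$. Thus $[W:R]$ is prime to $p$, and the centralizer of every $A$ is connected.

The latter condition implies that $H^*(BX;\Z_p)=S^R$ is polynomial, as is shown in \cite[proofs of Props.~4.1 and~4.4]{AG08}: $X$ is the product of a completed compact Lie group and exotic factors, the Lie factor has no $p$--torsion by results of Steinberg and Borel, the factor $\operatorname{DI}(4)$ cannot occur, and the other exotic factors have no torsion.

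Finally, $W$ acts on $\mathbf D$, which gives a homomorphism $W/R\to\Out(BX)$. It lifts to an action on $BX$, since the higher homotopy groups of $B\Aut(BX)$ are $\Z_p$--modules \cite{DW95}. The completed Borel construction realizes $W$. The assertions about the rings hold because $S^W$ and $S^W/p$ are the invariants of a group of order prime to $p$ on the polynomial rings $S^R$ and $S^R/p$.
\end{proof}

From now on $p\geq5$. We shall attach a discrete group to each standard subgroup, starting with a block $\Delta$. Write $\Omega=\Omega_\Delta$, and fix an identification as in Lemma~\ref{lattice} for each block. Choose a prime $q$ which generates $(\Z/p^2)^\times$. Let $\K=\F_q(\mu_{p^\infty})$ if $\Delta$ is symmetric, and $\K=\Q(\mu_{p^\infty})\subseteq\C$ if $\Delta$ is affine. In both cases $\Aut(\K)=\Z_p^\times$, acting on $\mu_{p^\infty}\cong\Q_p/\Z_p$ by multiplication. We identify $\dT_\Delta=[\Delta]/L_\Delta$ with the group of diagonal matrices of $p$--power order in $\SL_\Omega(\K)$. Its subgroup $L_\Delta^\sharp/L_\Delta$ consists of scalar matrices.

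If $\Delta$ is symmetric, let $G_\Delta\leq\GL_\Omega(\K)$ be the group of matrices whose determinant has order prime to $p$. Let $j\co\Delta\to G_\Delta$ be given by permutation matrices.

If $\Delta=F_g$ is affine, let $j\co\fS_\Omega\to\SL_\Omega(\K)$ send a permutation to its matrix multiplied by its sign. The element $j(g)$ and the kernel of $(g-1)^2$ on $\dT_\Delta$ generate an extraspecial group $\Gamma$ of order $p^3$. Its normalizer in $\SU(p)$ is a group $N_2\cong\Gamma\rtimes\SL_2(\F_p)$. This group lies in $\SL_\Omega(\Q(\zeta_p))$, being generated by monomial matrices in $\dT_\Delta j(\Delta)$ and the Fourier matrix divided by a Gauss sum, up to sign. Put
\[
N_1=\dT_\Delta\,j(\Delta),\qquad N_1^+=\dT_\Delta\,j(\fS_\Omega),\qquad N_{12}=N_1\cap N_2=N_1^+\cap N_2 .
\]
Here $N_{12}$ is the preimage of a Borel subgroup of $\SL_2(\F_p)$, and it contains $j(\Delta)$. We define $G_\Delta$ to be the amalgam $N_1*_{N_{12}}N_2$.

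In both cases $L_\Delta^\sharp/L_\Delta$ is central in $G_\Delta$. So $\dT$ acts on $G_\Delta$ by conjugation, through the projection $\dT\to[\Delta]/L_\Delta^\sharp$. For a standard subgroup $\Sigma=\prod\Delta$, the group $\dT_\Sigma=\prod\dT_\Delta$ embeds in $\dT$ by Lemma~\ref{lattice}. Let $G_\Sigma$ be the quotient of $(\prod G_\Delta)\rtimes\dT$ in which the two copies of $\dT_\Sigma$ are identified. It contains $\dT$, it comes with a homomorphism $j\co\Sigma\to G_\Sigma$, and it is an extension
\begin{equation}\label{extension}
1\to\prod G_\Delta\to G_\Sigma\to\dT/\dT_\Sigma\to1 .
\end{equation}

\begin{lemma}\label{cohomology}
Restriction to $\dT$ gives an isomorphism $H^*(G_\Sigma;\Z_p)\cong S^\Sigma$.
\end{lemma}

\begin{proof}
We first show that $H^*(G_\Delta;\Z_p)\cong S_\Delta^\Delta$ for a block $\Delta$, where $S_\Delta=\Z_p[L_\Delta]$. Let $\Delta$ be symmetric. By Quillen \cite{Qui72}, $H^*(\GL_\Omega(\K))$ restricts isomorphically to the symmetric polynomials $\F_p[c_1,\dots,c_{|\Omega|}]$. The quotient $\GL_\Omega(\K)/G_\Delta=\mu_{p^\infty}$ is covered by scalar matrices, so it acts trivially on $H^*(G_\Delta)$. The Eilenberg--Moore spectral sequence gives $H^*(G_\Delta)=\F_p[c_2,\dots,c_{|\Omega|}]=S_\Delta^\Delta/p$, as required.

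Let $\Delta$ be affine, and put $G^+=N_1^+*_{N_{12}}N_2=N_1^+*_{N_1}G_\Delta$. The normalizer decomposition of $B\SU(p)$, computed in \cite{BCGLS}, says that $BG^+$ is $\F_p$--equivalent to $B\SU(p)$. The natural map $BG^+\to B\SU(p)$ is injective on cohomology, as one sees by restricting to $\dT_\Delta$, so it is such an equivalence. Hence $H^*(G^+;\Z_p)\cong S_\Delta^{\fS_\Omega}$. A subgroup of order $p$ has exactly one fixed point on $\fS_\Omega/\Delta$, and therefore
\begin{equation}\label{projective}
\Z_p[\fS_\Omega/\Delta]=\Z_p\oplus\Pi\quad\text{with $\Pi$ a projective $\Z_p[\fS_\Omega]$--module.}
\end{equation}
By Shapiro's lemma $H^*(N_1^+;\Z_p)\to H^*(N_1;\Z_p)$ is injective, with cokernel
\[
H^*(N_1^+;\Pi)\cong(S_\Delta\otimes\Pi)^{\fS_\Omega}\cong S_\Delta^\Delta/S_\Delta^{\fS_\Omega},
\]
where the identification is by restriction to $\dT_\Delta$. The pairs $(BN_1^+,BN_1)$ and $(BG^+,BG_\Delta)$ have the same relative cohomology. For degree reasons we thus get a short exact sequence
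\[
0\to S_\Delta^{\fS_\Omega}\to H^*(G_\Delta;\Z_p)\to S_\Delta^\Delta/S_\Delta^{\fS_\Omega}\to0,
\]
and the five lemma shows that $H^*(G_\Delta;\Z_p)\to S_\Delta^\Delta$ is an isomorphism.

In \eqref{extension} the quotient is a discrete torus, and $G_\Sigma$ acts on the kernel by inner automorphisms. So the mod $p$ spectral sequence of this extension is concentrated in even degrees, and it injects into that of $\dT_\Sigma\to\dT\to\dT/\dT_\Sigma$. Hence $H^*(G_\Sigma;\Z_p)$ is a pure submodule of $S^\Sigma$. The two have the same Poincar\'e series, so they are equal.
\end{proof}

These groups are strictly functorial. Suppose that $w\Sigma w^{-1}\leq\Sigma'$, with $\Sigma$ and $\Sigma'$ standard. Each block $\Delta$ of $\Sigma$ is conjugated into a block $\Delta'$ of $\Sigma'$, and $w$ induces an injection $\Omega_\Delta\to\Omega_{\Delta'}$, which is bijective in the affine case. By Lemma~\ref{lattice}, the map $w\co L_\Delta\to L_{\Delta'}$ is $\lambda$ times the map induced by this injection, for a unique $\lambda\in\Z_p^\times$. Applying $\lambda\in\Aut(\K)$ to the entries of a matrix, relabeling the coordinates and extending by the identity gives a homomorphism $G_\Delta\to G_{\Delta'}$. In the affine case we do this on $N_1$ and $N_2$ separately.

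This homomorphism agrees with $w$ on $\dT_\Delta$. It is compatible with the actions of $\dT$: for $u\in U$, the coordinates in $\Omega_\Delta$ of the projection of $wu$ to $[\Delta']$ are, up to a common additive constant, $\lambda$ times those of the projection of $u$ to $[\Delta]$. Different blocks have commuting images. So together with $w\co\dT\to\dT$ these maps define a homomorphism $w_*\co G_\Sigma\to G_{\Sigma'}$. Directly from the definitions we have, for $s\in\Sigma$,
\begin{equation}\label{functor}
(w'w)_*=w'_*w_*,\qquad w_*j(s)=j(wsw^{-1}),\qquad s_*=\text{conjugation by }j(s).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{existence}]
By Lemma~\ref{reflection} we may assume that $p\geq5$. In analogy with the linking systems of \cite{BLO03}, let $\cL$ be the following category. Its objects are the standard subgroups. A morphism $\Sigma\to\Sigma'$ is a pair $(\gamma,w)\in G_{\Sigma'}\times W$ with $w\Sigma w^{-1}\leq\Sigma'$, subject to the relations $(\gamma j(s),w)=(\gamma,sw)$ for $s\in\Sigma'$. Composition is given by $(\gamma',w')(\gamma,w)=(\gamma'w'_*(\gamma),w'w)$, which is well defined by \eqref{functor}.

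Forgetting $\gamma$ is a functor to the category $\cO$ of the $W$--sets $W/\Sigma$ with $\Sigma$ standard. The lifts to $\cL$ of a morphism with target $W/\Sigma$ are permuted simply transitively by $G_\Sigma$. Hence the inclusion of $G_\Sigma$ in the comma category over $W/\Sigma$ has a left adjoint, and that category has nerve $BG_\Sigma$. By Lemma~\ref{cohomology} we obtain a spectral sequence
\[
E_2^{i,*}=\lim\nolimits^i_{\cO}S^\Sigma\Longrightarrow H^*(|\cL|;\Z_p).
\]
The higher limits vanish by a transfer argument of the kind used in \cite{JM92,Dwy97}. They are the cohomology groups of $\Hom_W(C_*(E),S)$, where $E=\operatorname{hocolim}_{\cO}W/\Sigma$. For a $p$--subgroup $Q$, the space $E^Q$ is equivalent to the poset of standard subgroups containing $Q$, which is contractible by Proposition~\ref{standard}. So $E$ is equivariantly contractible for a Sylow subgroup $P$, and the augmented complex $C_*(E;\Z_p)$ has a $P$--linear contraction. Averaging over $W/P$ gives a $W$--linear one. Thus $E_2$ is $S^W$, concentrated in $i=0$. The trivial subgroup is standard, and its automorphism group in $\cL$ is $\dT\rtimes W$. The resulting map $BT\to|\cL|\pcom$ is a realization of $W$.

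For the remaining assertions, let $\Sigma$ be a standard subgroup containing $P$. By the transfer it suffices to show that $S^\Sigma$ is Cohen--Macaulay and that $H^1(\Sigma;S)=0$. Form $\Sigma^+$ by replacing each affine block $\Delta$ of $\Sigma$ with the symmetric group of $\Omega_\Delta$. This group preserves $L$ by Lemma~\ref{lattice}. Let $\Sigma'$ be the product of some of the factors of $\Sigma^+$. The construction of $G_{\Sigma'}$ and the proof of Lemma~\ref{cohomology} apply, with all factors treated as symmetric blocks. The spectral sequence there shows that $S^{\Sigma'}$ is polynomial, and so $H^1(\Sigma';S)=0$. By \eqref{projective}, $\Z_p[\Sigma^+/\Sigma]$ is a summand of a finite sum of modules $\Z_p[\Sigma^+/\Sigma']$. Hence $H^1(\Sigma;S)=0$, and $S^\Sigma$ is a summand of a finite sum of the Cohen--Macaulay $S^{\Sigma^+}$--modules $S^{\Sigma'}$.
\end{proof}

\section{From $\Z_p$ to $\Z$}\label{Z-section}

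We now assemble the results at a single prime, and then combine the primes.

\begin{proof}[Proof of Theorem~\ref{mainthm} and Corollaries~\ref{small} and~\ref{invariants}]
Suppose that $H^*(Y;\Lambda)\cong H$. If $\Lambda=\Z_p$, then $H$ is torsion free, and so $H^*(Y)=H/p$. In both cases Proposition~\ref{weyl} shows that $Y\pcom$ realizes a finite group $W$, which is admissible by Proposition~\ref{necessity}. The converse and the last assertion of the theorem follow from Proposition~\ref{existence}. Corollary~\ref{small} follows from Lemma~\ref{reflection}.

For odd $p$, a realization of $W$ has cohomology $\F_p[L/p]^W$ as an unstable algebra, by Proposition~\ref{existence}. The ring $\F_p[V]^G$ is always a finitely generated normal domain, and as an unstable algebra it determines the pair $(G,V)$, by (R1) and Galois theory. This proves Corollary~\ref{invariants}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainZ}]
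The domain $H=H^*(X;\Z)$ is torsion free and concentrated in even degrees. So $H^*(X;\Z/p^k)=H/p^k$ and $H^*(X;\Z_p)=H\otimes\Z_p$. The latter ring is normal, because $\Z\to\Z_p$ is a regular homomorphism, and being connected graded it is a domain. By Theorem~\ref{mainthm} there is, for each prime $p$, an admissible group $W_p\leq\GL(L_p)$ with $H\otimes\Z_p\cong\Z_p[L_p]^{W_p}$. Let $R_p\leq W_p$ be generated by the reflections.

Let $\pi$ be the fundamental group of the smooth locus of the complex variety $\operatorname{Spec}(H\otimes\C)$. A field embedding $\Q_p\to\C$ identifies this variety with $\C^n/W_p$, and we recall why this gives $\pi\cong W_p/R_p$ (cf.\ \cite{Pri67}). By the theorems of Shephard--Todd--Chevalley and Steinberg, the image of a vector is a smooth point if and only if its stabilizer lies in $R_p$. The smooth locus is therefore the quotient, by a free action of $W_p/R_p$, of an open subset of $\C^n/R_p\cong\C^n$. The complement of this subset has codimension at least $2$, so the subset is simply connected.

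Lemma~\ref{reflection} for $p=2$ shows that $\pi$ has odd order. If $p$ is odd, then every $p$--cycle $g\in W_p$ is a product of two involutions of $F_g$, and so has trivial image in $\pi$. By Proposition~\ref{cycles}(2), $p$ does not divide $|\pi|$. Hence $\pi$ is trivial, and $W_p=R_p$ for all $p$. By Lemma~\ref{reflection}, $H\otimes\Z_p$ is polynomial for all $p$. Then $H\otimes\Q$ is polynomial as well, and $H$ is polynomial by \cite[Lem.~3.2]{AG08}.
\end{proof}

\begin{rem}
Normality is needed in Theorem~\ref{mainZ}, since $H^*(\C P^\infty/\C P^1;\Z)=\Z[x^2,x^3]$. The theorem also fails when any single prime $p$ is inverted. Let $\Z/p$ permute the factors of $(\C P^\infty\times\C P^\infty)^p$ cyclically. The $\Z[\frac1p]$--cohomology of the Borel construction is the ring of invariants, which is normal and not polynomial.
\end{rem}

\begin{rem}
Our results classify rings. We have not shown that an admissible group determines its realization up to homotopy, as it does for reflection groups by the classification of $p$--compact groups \cite{AGMV08,AG09}. Nor have we treated normal domains over $\F_2$ with elements of odd degree; for polynomial rings that case is \cite[Thm.~1.4]{AG09}.
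\end{rem}

\end{document}
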